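\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Add}{\operatorname{Add}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\res}{{\restriction}}
\newcommand{\cat}{{}^\frown}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bM}{\mathbb M}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
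\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\TT}{\mathsf T}
\newcommand{\LL}{\mathsf L}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}

\title{One exponential of the spread can bound every Hausdorff space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove it consistent, relative to a supercompact cardinal with a measurable cardinal above it, that every Hausdorff space $X$ has at most $2^{s(X)}$ points and at most $2^{s(X)}$ regular open sets. Here $s(X)$ is the spread of $X$, and its value is arbitrary. Thus no ZFC example can show that the second exponential in the Hajnal--Juh\'asz inequality $|X|\le 2^{2^{s(X)}}$ is needed. In the same model every regular space has weight at most $2^{s(X)}$. This answers both parts of a problem of Dow and Juh\'asz.
\end{abstract}

\maketitle

\section{Introduction}

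All spaces in this paper are infinite. We write $s(X)$, $hL(X)$ and $w(X)$ for the spread, the hereditary Lindel\"of degree and the weight of $X$. The numbers of open and of regular open subsets of $X$ are $o(X)$ and $\rho(X)$.

Improving a bound of de Groot \cite{dG}, Hajnal and Juh\'asz \cite{HJ} showed in 1967 that Hausdorff spaces satisfy $|X|\le 2^{2^{s(X)}}$. Whether a single exponential suffices was already asked in \cite{J71}. Consistently it does not, see for instance Fedorchuk \cite{Fe} and Juh\'asz and Shelah \cite{JS}. These examples need extra axioms, so they leave open whether the single exponential bound can be true.

For countable spread it can, by a theorem of Todor\v cevi\'c \cite{To}. Dow and Juh\'asz \cite{DJ} recently obtained a model in which, in addition, regular spaces of countable spread have only $\mathfrak c$ open sets. Their tool is a partition relation for half graphs. Such relations are studied at all cardinals by Shelah \cite{Sh918}. The bounds stated there are $|X|\le 2^{hd(X)^+}$ and $w(X)\le 2^{hL(X)^+}$, where $hd$ is hereditary density, in a model with $2^\mu=\mu^+$ at strong limit singular $\mu$. None of this excludes a ZFC counterexample of some larger spread. Problem 2.10 of \cite{DJ} asks whether $|X|\le 2^{s(X)}$ can hold for all regular, or even all Hausdorff, spaces, and whether $w(X)\le 2^{hL(X)}$ can hold for all regular spaces. We answer both questions affirmatively.

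\begin{theorem}\label{main}
Assume GCH, let $\lambda$ be measurable and let $\kappa<\lambda$ be $\lambda^+$-supercompact. Then some generic extension contains a transitive model of ZFC in which every Hausdorff space $X$ satisfies
\[|X|\le 2^{s(X)}\qquad\text{and}\qquad \rho(X)\le 2^{s(X)}.\]
\end{theorem}

As usual, GCH can be forced over a model with a supercompact and a larger measurable. Regular spaces have $w(X)\le\rho(X)$, and all spaces have $s(X)\le hL(X)$ and $o(X)\le w(X)^{hL(X)}$. This gives the following.

\begin{corollary}\label{cor}
In that model every regular space satisfies $w(X)\le 2^{s(X)}$ and $o(X)\le 2^{hL(X)}$.
\end{corollary}

The last section shows in ZFC that regularity cannot be dropped from the corollary.

The main difficulty is at strong limit singular values of the spread. In place of half graphs we use a partition principle for the tree $2^{<\lambda}$, which is introduced in Section 2. Sections 3--5 obtain it at the power sets of regular and of singular cardinals. The final model, built in Section 6, lies inside a Radin extension.

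Several ingredients are borrowed. The pseudo products are those of Shelah \cite{Sh276} and of Fuchino, Shelah and Soukup \cite{FSS}, and they are also used in \cite{DJ}. We combine them with terms in the manner of Mitchell \cite{Mi}. Measurability after adding Cohen sets is the hypothesis behind the tree partition theorems of \cite{Sh288} and \cite{DS}. Radin forcing \cite{Ra} with interleaved posets guided by filters is due to Foreman and Woodin \cite{FW}, and our Prikry lemma follows the usual pattern, see \cite{Gi}. Altering a generic filter in order to control a lifted embedding is an idea of Woodin. The use of a short family of sequences of homogeneous sets below a singular cardinal was suggested by Garti and Shelah \cite{GS}.

For cardinal functions we follow \cite{J80}, and for iterations and liftings \cite{Cu}. A poset is $\tau$-closed if its decreasing sequences of length $<\tau$ have lower bounds. Two standard facts are used repeatedly.
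\begin{itemize}
\item[(E)] (Easton's lemma) If $P$ is $\tau$-cc and $Q$ is $\tau$-closed, then $P$ remains $\tau$-cc after forcing with $Q$, and every $({<}\tau)$-sequence of ordinals added by $P\times Q$ is added by $P$.
\item[(M)] If $N_0\subset N_1$ are models of ZFC and $H$ is generic over $N_1$ for a poset in $N_0$, then every set of ordinals in $N_0[H]\cap N_1$ belongs to $N_0$.
\end{itemize}

\section{A tree principle implying that spaces of small spread are small}

In this section $\lambda=2^{<\lambda}$ is weakly inaccessible, and $T$ is the tree of binary sequences of length $<\lambda$, enumerated in order type $\lambda$.

\begin{definition}
(i) A \emph{coloring} is a family $c=\langle c_t:t\in T\rangle$ of partial functions from $T$ to $2$ such that each $\dom c_t$ is dense in $T$, and $c_t(s')=c_t(s)$ whenever $s\in\dom c_t$ and $s\subset s'$.

(ii) $\TT(\lambda)$ says that for every coloring $c$ and every $\nu<\lambda$ there are nodes $t_i,t_i',x_i,y_i$ $(i<\nu)$ with
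\[t_i\cat0\subset y_i,\qquad t_i\cat1\subset t_i',\qquad t_i'\cat 0\subset x_i,\]
such that for $i\ne j$ the values $c_{t_j}(y_i)$, $c_{t_j}(x_i)$ and $c_{t_j'}(x_i)$ are defined and equal.

(iii) Given $c$, a node $t$ \emph{allows $\eps$ at $s$} if every $s'\supset s$ among the first $\dom(t)$ nodes of $T$ has an extension to which $c_t$ gives the value $\eps$. This property passes from $s$ to its extensions.

(iv) A \emph{frame} for $c$ consists of nodes $s_i$ and values $\eps_{ij}<2$ $(i,j<\lambda)$ such that, for each $j$, the nodes that allow $\eps_{ij}$ at $s_i$ for all $i\neq j$ are dense above $s_j$.
\end{definition}

\begin{lemma}\label{frame}
If every coloring has a frame, then $\TT(\lambda)$ holds. Moreover, $\TT(\lambda)$ is preserved by $\lambda$-closed forcing.
\end{lemma}

\begin{proof}
Start with $x_i=y_i=s_i$ for $i<\nu$. We treat the indices $j<\nu$ in turn, take unions at limits, and keep $x_j=y_j$ until $j$ is treated. At step $j$ choose $t_j\supset x_j$ allowing $\eps_{ij}$ at $s_i$ for all $i\ne j$, and so long that all current $x_i,y_i$ are among the first $\dom(t_j)$ nodes. Extend $x_i$ and $y_i$, for $i\neq j$, so that $c_{t_j}$ gives them the value $\eps_{ij}$. Do the same once more with a node $t_j'\supset t_j\cat1$. Then replace $y_j$ and $x_j$ by $t_j\cat0$ and $t_j'\cat0$. The final nodes are as required.

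A $\lambda$-closed forcing does not change $T$. Below any condition, a decreasing $\lambda$-sequence of conditions interprets a name for a coloring as a coloring of the ground model. A configuration for the latter involves fewer than $\lambda$ values, so one condition of the sequence forces them all.
\end{proof}

\begin{definition}
$\LL(\lambda)$ says that some $\lambda$-closed poset $Q$ adds a nonprincipal ultrafilter $\dot D$ on the ground model subsets of $\lambda^+$ which is closed under intersections of ground model families of size $\lambda$.
\end{definition}

This is the familiar situation after a measurable cardinal is L\'evy collapsed to $\lambda^+$, see \cite{GJM}.

\begin{theorem}\label{top}
Assume $\TT(\lambda)$ and $\LL(\lambda)$. If $X$ is Hausdorff and $s(X)<\lambda$, then $|X|\le\lambda$ and $\rho(X)\le\lambda$.
\end{theorem}

\begin{proof}
Put $\nu=s(X)^+<\lambda$. Call a family of pairs $(P^0,P^1)$ of disjoint subsets of $\lambda^+$ \emph{splitting} if for each $r\in Q$ there are a pair in the family and $r_0,r_1\le r$ with $r_d\Vdash P^d\in\dot D$ for $d<2$.

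\begin{claim}
A splitting family contains pairs $(P_i^0,P_i^1)$ and $(R_i^0,R_i^1)$ $(i<\nu)$ for which there are $a_i\in P_i^0$ and $b_i\in P_i^1\cap R_i^0$ with
\[a_i\in P^0_j\iff b_i\in P^0_j\iff b_i\in R^0_j\qquad(i\ne j).\]
\end{claim}

\begin{proof}
By recursion on the length of $t\in T$ choose conditions $r_t$, decreasing along branches, and pairs $(P^0_t,P^1_t)$ with $r_{t\cat d}\Vdash P_t^d\in\dot D$. Arrange also that $r_{t\cat d}$ decides ``$P_s^0\in\dot D$'' for each $s$ that is shorter than $t$ and is among the first $\dom(t)$ nodes. Let $c_s(t)$ be the truth value given to this statement by $r_t$, if there is one. This is a coloring. Apply $\TT(\lambda)$ and take the pairs attached to $t_i$ and $t_i'$. Consider the sides of all these pairs and their complements. Pick $a_i$ in all of these sets that $r_{y_i}$ forces into $\dot D$, and pick $b_i$ in the same way from $r_{x_i}$.
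\end{proof}

Suppose that $|X|>\lambda$. We may assume that the underlying set of $X$ is $\lambda^+$ and that $hL(X)\le\lambda$. Indeed, if $hL(X)>\lambda$, take a right separated subspace of size $\lambda^+$. Its isolated points are dense in it, so it has at most $2^{s(X)}\le\lambda$ regular open sets. These generate a coarser Hausdorff topology, which we use instead.

The pairs of disjoint open sets form a splitting family. For if $r$ witnessed the contrary, then every point but at most one would have an open neighborhood that $r$ forces out of $\dot D$. At most $\lambda$ of these neighborhoods have the same union as all of them, contrary to the completeness of $\dot D$. Now apply the Claim. The open set $P_j^1\cap R_j^0$ contains $b_j$ and no $b_i$ with $i\neq j$. This is a discrete subspace of size $\nu$, a contradiction.

So $|X|\le\lambda$. Suppose that $O_a$ $(a<\lambda^+)$ are distinct regular open sets. For $p\in X$ put
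\[P^0_p=\{a:p\in O_a\},\qquad P^1_p=\{a:p\notin\overline{O_a}\}.\]
These pairs are splitting too. Otherwise some $r$ forces one side of each pair out of $\dot D$, and we can choose $a\ne b$ outside all those sides. Say $O_a\not\subset O_b$. Then there is $p\in O_a\setminus\overline{O_b}$, so $a\in P_p^0$ and $b\in P_p^1$, which is impossible. Apply the Claim, and let $p_j$ be a point that gives the pair $(P_j^0,P_j^1)$. Then $O_{a_j}\setminus\overline{O_{b_j}}$ contains $p_j$ and no $p_i$ with $i\ne j$, again a contradiction.
\end{proof}

Our methods leave the following questions open.

\begin{problem}
Is it consistent that $o(X)\le 2^{s(X)}$ for all regular spaces $X$?
\end{problem}

\begin{problem}
What is the consistency strength of the conclusion of Theorem \ref{main}?
\end{problem}

\section{on the preparation}

Let $V_0$ satisfy the hypothesis of Theorem \ref{main}. The following notation refers to $V_0$. Let $\cA$ be the set of inaccessible $\alpha\le\kappa$ that are limits of measurables, and let $\cA^*$ consist of the members of $\cA$ that are limit points of $\cA$. For $\alpha\in\cA$ let $\lambda_\alpha$ be the least measurable above $\alpha$, and put $\lambda_0=\omega$. For $\gamma<\kappa$ in $\cA\cup\{0\}$ let $\gamma'$ be the next member of $\cA$ and let $\theta_\gamma$ be the least measurable above $\lambda_\gamma$. Thus $\lambda_\gamma<\theta_\gamma<\gamma'$, and $\kappa$ is $\lambda_\kappa^+$-supercompact.

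\begin{definition}
Let $\tau\le\alpha$ be regular, with $\alpha$ inaccessible.

(i) The \emph{pseudo product} $\bC(\tau,\alpha,I)$ consists of the partial functions from $I$ to $\tau^{<\tau}$ of size $\le\alpha$. We let $q\le p$ if $q(\xi)\supset p(\xi)$ for all $\xi\in\dom p$, with equality for all but fewer than $\tau$ of them.

(ii) $\Add(\tau,I)$ is the suborder of conditions of size $<\tau$.

(iii) $\bZ(\alpha,I)$ consists of the partial functions from $I$ to $V_\alpha$ of size $\le\alpha$, ordered by reverse inclusion.
\end{definition}

The pseudo product is $\tau$-directed closed, and it factors over any partition of $I$ into two sets. If $2^\alpha=\alpha^+$, all three posets are $\alpha^{++}$-Knaster by the $\Delta$-system lemma. Coordinatewise concatenation projects a dense part of $\bZ(\alpha,I)\times\Add(\tau,I)$ onto $\bC(\tau,\alpha,I)$. Here and later a value outside $\tau^{<\tau}$ is read as the empty sequence. So generics $Z$ and $\langle a_\xi:\xi\in I\rangle$ give a generic for the pseudo product, with generic functions $Z(\xi)\cat a_\xi$.

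We force over $V_0$ with an Easton support iteration that is nontrivial at the stages $\alpha\in\cA$, and call the result $V$. Let $U=U_\alpha$ be the model reached before stage $\alpha$. Write $\lambda=\lambda_\alpha$ and $\sigma=\alpha^{++}$, and work in $U$. Put
\[\bC=\bC(\alpha,\alpha,\lambda),\qquad \bZ_\alpha=\bZ(\alpha,\lambda).\]
For inaccessible $\iota\in(\alpha,\lambda]$ let $\bS_\iota$ be the set of $\bC(\alpha,\alpha,\iota)$-names for members of $\iota^{<\iota}$, ordered by forced end extension. It is $\iota$-closed and, up to equivalence, has size $\iota$. Let $\bE$ be the Easton product of the $\bS_\iota$ with $\iota<\lambda$. It is $\sigma^+$-closed and preserves cofinalities.

The forcing at stage $\alpha$ is the set $\bM=\bC\times\bE$ with the following order: $(p',q')\le(p,q)$ if $p'\le p$ and $p'\res\iota\Vdash q'(\iota)\supset q(\iota)$ for all $\iota\in\dom q$. It is $\alpha$-directed closed, has size $\lambda$, and is a projection of the product $\bC\times\bE$. Its generic is determined by a $\bC$-generic $g$ together with one function $\iota\to\iota$ for each $\iota$. Note that $\bZ_\alpha$ is not part of the iteration.

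\begin{lemma}\label{prep}
In $V$ each $\theta_\gamma$ is measurable. For $\alpha\in\cA$ the cardinal $\lambda=\lambda_\alpha$ is weakly inaccessible and $2^\alpha=2^{<\lambda}=\lambda$. The poset $\bZ_\alpha$ is $\alpha$-closed and adds no $\alpha$-sequences of ordinals, and $\bZ_\alpha\times\Add(\tau,\lambda)$ is $\alpha^{++}$-cc for regular $\tau<\alpha$.
\end{lemma}

\begin{proof}
At $\theta_\gamma$ the iteration factors into a small and a highly closed part. The stages after $\alpha$ add no subsets of $\lambda$. The arithmetic and the chain condition follow from the projection from $\bC\times\bE$, the Knaster property and (E).

Finally, $\bM$ is a projection of $\Add(\alpha,\lambda)\times\bZ_\alpha\times\bE$. Force with this product and one more copy of $\bZ_\alpha$. By (E) all new $\alpha$-sequences come from the first factor. So by (M) the extra copy adds none over the extension by $\bM$.
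\end{proof}

For the rest of the section fix $\alpha$. Only subsets of $\lambda$ will matter, so we argue as if $V$ were the extension of $U$ by $\bM$. Forcing with the quotient, we enlarge $V$ to $V^1=U[g][\Gamma]$, where $g\times\Gamma$ is generic for $\bC\times\bE$. Let $i:U\to U'$ be the ultrapower by a normal measure on $\lambda$, and put
\[\bT=(\lambda^{<\lambda})^{U[g]},\qquad\bC'=\bC(\alpha,\alpha,i(\lambda)\setminus\lambda)^U.\]

\begin{lemma}\label{emb}
If $\bx:\lambda\to\lambda$ and $g'$ are generic for $\bT\times\bC'$ over $V^1$, then in $V^1[\bx][g']$ the embedding $i$ lifts to $i:V\to N$, with $i(g)=g\times g'$ and $\bx\in N$. The $\sigma$-sequences of ordinals of $V^1[\bx]$ lie in $U[g]$, and those of $V^1[\bx][g']$ lie in $U'[g\times g']$. The poset $\bC'$ is $\sigma$-cc in $V^1[\bx]$.
\end{lemma}

\begin{proof}
We have $i(\bE)=\bE\times\bS_\lambda\times\bE'$. The factor $\bE'$ is $\lambda^+$-closed and has $\lambda^+$ maximal antichains in $U'$, as counted in $U$. So $U$ contains a $U'$-generic filter on it. In a further extension $\bx$ is induced by a generic for $\bS_\lambda$. With $\Gamma$ and $g\times g'$ these filters give a generic for $i(\bM)$ that contains the generic for $\bM$ and depends on the $\bS_\lambda$-generic only through $\bx$. This lifts $i$. The rest follows from (E), because $i(\bC)$ is $\sigma$-cc, $\bE\times\bS_\lambda$ is $\sigma^+$-closed, and $U'$ is closed under $\lambda$-sequences in $U$.
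\end{proof}

We shall use the lemma twice, in the following setting. Let $G$ be $V$-generic for a $\sigma$-cc poset $\bP$ of size $\lambda$. We choose $V^1$ so that $G$ is generic over it. Let $W=L[Y]$, where $Y\in V[G]$ is a subset of $\lambda$ and $H(\lambda)^V\in L[Y]$. In $W$ the cardinal $\lambda=2^{<\lambda}$ is weakly inaccessible. Let $T$ be the tree of $W$, let $c\in W$ be a coloring, and let $e\in W$ map $\lambda$ onto $T$, with $e(0)=\langle0\rangle$. For $p\in(\lambda^{<\lambda})^V$ let $\bar e(p)\in T$ be the concatenation of the nodes $e(p(\eta))$.

If $G'\supset i[G]$ is generic for $i(\bP)$ over $V^1[\bx][g']$, then $i$ lifts to $V[G]$ and fixes each member of $H(\lambda)^{V[G]}$. Put $t^*=i(\bar e)(\bx)$. This is a node of $i(T)$ of length $\lambda$, and the first $\lambda$ nodes of $i(T)$ are those of $T$. We note two facts.
\begin{itemize}
\item[(A)] Every $s\in T$ has an extension $s\cat e(\ell)$ at which $t^*$ allows $0$ or $1$.
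\item[(B)] Given $G$, $p\in\bT$ and $s\supset\bar e(p)$ in $T$, we can choose $\bx\supset p$, $g'$ and $G'$ so that $t^*\supset s$.
\end{itemize}
For (A), if $t^*$ does not allow $0$ at $s$, then some $s'\supset s$ in $T$ has no extension of value $0$, so $t^*$ allows $1$ at $s'$. For (B), extend $p$ by one entry so that $\bar e(p)=s$. The maximal antichains of $\bP$ in $V^1$ lie in $V$ and have size $<\sigma$. Hence $r\mapsto(p,1,i(r))$ embeds $\bP$ completely into $(\bT\times\bC')*i(\bP)$ below $p$.

\begin{proposition}\label{succ}
If $\bP=P\times\bC(\tau,\alpha,\lambda)^U$, where $\tau<\alpha$ and $P\in V_\alpha$, then $\TT(\lambda)$ holds in every such $W$.
\end{proposition}

\begin{proof}
We work in $U[\Gamma]$ with
\[K=P\times\bC(\alpha,\alpha,i(\lambda))\times\bC(\tau,\alpha,i(\lambda)).\]
Its restriction $K^-$ to $P$ and the coordinates below $\lambda$ adds $g\times G$, while $K*\bT$ adds the lifted embedding. Let $k_0\in K^-$ force that given names denote $Y,c,e$ as above. It suffices to extend $k_0$ in $K^-$ so as to force that $c$ has a frame in $W$.

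Say that $k\in K$ \emph{splits} $p\in\bS_\lambda$ if there are $p_0,p_1\le p$ in $\bS_\lambda$ and $\eps_0,\eps_1<2$ such that
\[(k,p_d)\Vdash\text{``$t^*$ allows $\eps_d$ at $\bar e(p_{1-d})$''}\qquad(d<2).\]
Two applications of (A) show that densely many $k$ split any given $p$.

\begin{claim}
There are $k^*\le k_0$ and $p^*$ such that, for every $p\le p^*$ and every set $J$ of at most $\alpha$ coordinates, $p$ is split by some $k\le k^*$ that agrees with $k^*$ on $P$ and on $J$.
\end{claim}

\begin{proof}
Suppose not. Only $\alpha^+$ conditions are supported in a given set of size $\alpha^+$. So we can build increasing sets $J_\eta$ of size $\alpha^+$ and decreasing $p_\eta$, for $\eta<\alpha^+$, as follows. The set $J_0$ supports $k_0$. If $k\le k_0$ is supported in $J_\eta$, then no extension of $k$ that agrees with it on $P$ and on $J_{\eta+1}$ splits $p_{\eta+1}$. Now let $k'\le k_0$ split a lower bound of all the $p_\eta$. The restriction $k$ of $k'$ to $P$ and $\bigcup_\eta J_\eta$ is supported in some $J_\eta$, a contradiction.
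\end{proof}

Go through $2^{<\alpha}$ level by level, in $\alpha$ steps. Put $p_\emptyset=p^*$ and take lower bounds at limit levels. Given $p_f$, choose $k_f\le k^*$ that splits it, with witnesses $p_{f\cat d}$ and $\eps_{f\cat d}$. By the Claim we can make $k_f$ agree with $k^*$ on $P$ and on the supports of $k^*$ and of all earlier conditions. The union $k$ of the $k_f$ is then a condition below all of them.

Suppose that the generic for $K^-$ contains the restriction of $k$. For $F\in(2^\alpha)^V$ let $p_F\in\bT$ be the union of the values of the names $p_{F\res\eta}$, and put $s_F=\bar e(p_F)$. If $F'$ first differs from $F$ at $\eta$, put $\eps_{F'F}=\eps_{F\res(\eta+1)}$. This system belongs to $W$ and has $\lambda$ indices.

Given $s\supset s_F$, choose the remaining generics as in (B), and so that they contain the rest of $k$. This is possible because $K$ is a product. Then $t^*\supset s$ allows $\eps_{F'F}$ at $s_{F'}$ for all $F'\neq F$. In fact it allows $\eps_{F\res(\eta+1)}$ at $\bar e(p_{(F\res\eta)\cat(1-F(\eta))})$ for every $\eta<\alpha$. The sequence of these $\alpha$ nodes and values is fixed by $i$, so by elementarity some node of $T$ above $s$ does the same. Thus we have a frame.
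\end{proof}

\section{on the Radin forcing}

We work in $V$. For $\gamma<\beta$ in $\cA\cup\{0\}$ put
\[\bA(\gamma,\beta)=\Col(\lambda_\gamma,\theta_\gamma)\times\Add(\lambda_\gamma,\lambda_\beta).\]
For $\gamma<\beta$ in $\cA^*\cup\{0\}$ put
\[\bQ(\gamma,\beta)=\bZ_{\gamma'}\times\bA(\gamma,\gamma')\times\bA(\gamma',\beta),\]
and let $\bB(\gamma,\beta)$ be its Boolean completion. The poset $\bQ(\gamma,\beta)$ is $\lambda_\gamma$-closed and $\gamma''$-cc, and it has size $\lambda_\beta$. Note that $\gamma''<\beta$.

We define points $w$, their posets $\bR_w$ and their goodness by recursion on an ordinal $\kappa_w\in\cA^*$.

\begin{definition}
A \emph{trivial point} is an ordinal $\beta\in\cA^*$, and $\kappa_\beta=\beta$. A \emph{nontrivial point} is a triple $w=(\kappa_w,\cF_w,\cH_w)$ of the following kind.
\begin{enumerate}
\item $\cF_w$ is a $\kappa_w$-complete filter on the good points $v$ with $\kappa_v<\kappa_w$. It contains all tails, and the set of trivial points is positive.
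\item $\cH_w$ is a set of functions $b$, defined on the pairs $(v,\beta)$ with $v$ good, $\beta$ trivial and $\kappa_v<\beta<\kappa_w$, such that $b(v,\beta)\in\bB(\kappa_v,\beta)$.
\end{enumerate}
\end{definition}

\begin{definition}
Let $\gamma\in\cA^*\cup\{0\}$ be below $\kappa_w$. If $w=\beta$ is trivial, a \emph{block over $\gamma$ with top $w$} is a triple $(\beta,z,a)$ with $z\in\bZ_\beta$ and $0\ne a\in\bB(\gamma,\beta)$. Otherwise it is a tuple $x=(w,A,z,a,b)$ such that
\begin{enumerate}
\item $A\in\cF_w$, $b\in\cH_w$, and $\kappa_v>\gamma$ for all $v\in A$;
\item $z(\beta)\in\bZ_\beta$ and $a(\beta)\in\bB(\gamma,\beta)$ for trivial $\beta\in(\gamma,\kappa_w)$;
\item $a(\beta)$ and $b(v,\beta)$ are nonzero when $v,\beta\in A$;
\item $A\cap V_{\kappa_v}\in\cF_v$ and $b\res V_{\kappa_v}\in\cH_v$ for nontrivial $v\in A$.
\end{enumerate}
\end{definition}

A \emph{direct extension} $y\le^*x$ has the same top. In the trivial case it strengthens $z$ and $a$. In the nontrivial case it shrinks $A$ and strengthens $z,a,b$ at all arguments from the new set.

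For $v\in A$ we define a block $x\res v$ over $\gamma$ with top $v$. It is $(v,z(v),a(v))$ if $v$ is trivial, and otherwise it consists of the restrictions of $A,z,a,b$ to $V_{\kappa_v}$. The block $x\setminus v$ over $\kappa_v$ is obtained from $x$ by keeping the part of $A$ above $\kappa_v$ and replacing $a$ with $b(v,\cdot)$. To \emph{add the point} $v$ is to replace $x$ with the two blocks $x\res v$ and $x\setminus v$.

A condition of $\bR_w$ is a finite sequence of blocks. The first is over $0$, and each later one is over $\kappa_v$, where $v$ is the preceding top. The last top is $w$ and the others are good. Conditions are extended by adding points and by extending blocks directly. Every extension can be obtained by first adding points in increasing order and then extending directly. Below a condition in which $v$ is a top, $\bR_w$ is the product of a cone of $\bR_v$ and a poset of $V$.

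Let $G$ be generic for $\bR_w$. The tops other than $w$ that occur in $G$ are the \emph{points of $G$}. Each of them gives a generic $G\res v$ for $\bR_v$. If $w$ is nontrivial, their ordinals $\kappa_v$ form a club $C\subset\kappa_w$, whose limit points come exactly from the nontrivial points. If $\beta$ is the successor of $v$, then $G\res\beta$ is the product of $G\res v$ and a generic $Z_\beta\times G(\kappa_v,\beta)$ for $\bZ_\beta\times\bB(\kappa_v,\beta)$.

We say that $G$ \emph{follows $(A,z,b)$ above $v$} if all later points lie in $A$, $z(\beta)\in Z_\beta$ for all later trivial points $\beta$, and $b(v',\beta)\in G(\kappa_{v'},\beta)$ for each later point $v'$ with successor $\beta$. For $\pi\in\bR_v$ and a block $y=(w,A,z,a,b)$ over $\kappa_v$ we have the following criterion.
\begin{itemize}
\item[(F)] Let $v$ be a point of $G$ with successor $\beta$. If $\pi\in G\res v$, $a(\beta)\in G(\kappa_v,\beta)$ and $G$ follows $(A,z,b)$ above $v$, then $\pi\cat y\in G$.
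\end{itemize}
Indeed, take a condition of $G$ that forces all this and whose part up to $v$ extends $\pi$. Any point, or pair of consecutive points, that it permits can be added to it. So by separativity its later blocks lie below the corresponding pieces of $y$.

\begin{definition}
Trivial points are \emph{good}. A nontrivial point $w$, with $\alpha=\kappa_w$, is \emph{good} if the following hold.
\begin{itemize}
\item[(G1)] $\bR_w$ is $\alpha^{++}$-cc.
\item[(G2)] It is forced that, for each point $v$ of $G$, every bounded subset of $\lambda_{\kappa_v}$ lies in $V[G\res v]$.
\item[(G3)] It is forced that $L[Y]\models\TT(\lambda_\alpha)$ whenever $Y\subset\lambda_\alpha$, the sets $H(\lambda_\alpha)^V$ and $C$ belong to $L[Y]$, and $\alpha$ is singular in $L[Y]$.
\end{itemize}
\end{definition}

Trivial points also satisfy (G1) and (G2), by Lemma \ref{prep}, (E) and induction. For every point, $|\bR_w|\le\lambda_{\kappa_w}$.

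In the rest of this section and in the next, $U,\lambda,\sigma,\bC,\bM,g$ refer to $\alpha=\kappa$. Put
\[U^\xi=U[g\res(\lambda\setminus[\xi,\sigma))]\quad(\xi<\sigma),\qquad I_\gamma=[\gamma,\gamma'')\quad(\gamma\in\cA^*\cap\kappa).\]
The intervals $I_\gamma$ are disjoint. A \emph{local family} is a function $n$ that assigns to each good $v\in V_\kappa$, with $\gamma=\kappa_v$, a set of at most $\lambda_\gamma$ nice $\bR_v\times\bQ(\gamma,\kappa)$-names for functions from $I_\gamma$ to $3$. The next lemma is the key to the singular case. It provides just $\sigma$ sequences of sets that make all local families homogeneous.

\begin{lemma}\label{lift}
There are $j:V\to M$, with critical point $\kappa$ and $M$ closed under $\lambda^+$-sequences, a condition $q^*\in\bA(\kappa',j(\kappa))^M$, and sets $B^\xi_\gamma\subset I_\gamma$ of size $\lambda_\gamma$ $(\xi<\sigma$, $\gamma\in\cA^*\cap\kappa)$ with the following property. If $n\in U^\xi$ is a local family and $u$ is a good point of $M$ with $\kappa_u=\kappa$, then $q^*$ forces every member of $j(n)(u)$ to be constant on $j(B^\xi)_\kappa$.
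\end{lemma}

\begin{proof}
Start with a $\lambda^+$-supercompactness ultrapower of $V_0$. The image of the iteration begins with the whole iteration. Its later parts are $\lambda^{++}$-closed and have $\lambda^{++}$ maximal antichains in the target model, as counted in $V$. So Silver's argument lifts the embedding, in $V$, to $j:U\to M^-$, with $M^-$ closed under $\lambda^+$-sequences. It also gives an $M^-$-generic $g^*\supset j[g]$ for $j(\bC)$.

Let $g_\xi:\kappa\to\kappa$ be the $\xi$-th generic function, and fix in $U$ an enumeration of $V_\kappa$ in type $\kappa$. For each $\xi<\sigma$ we shall change the single value $g^*_{j(\xi)}(\kappa)$. Any set of such changes is made by an automorphism of $j(\bC)$ that lies in $M^-$ and fixes $j[g]$ pointwise. So we still get a lifting to $U[g]$. Its restriction to $U^\xi$ depends only on the changes made for indices below $\xi$.

We make the changes by recursion, together with decreasing conditions $q_\xi\in\bA=\bA(\kappa',j(\kappa))$. At step $\xi$ the names in the sets $j(n)(u)$, for $n\in U^\xi$, are already determined. There are at most $\lambda^+$ of them, so their set lies in $M^-$. Force with $\bA$ below $q_\xi$. Each name becomes a name for one of the posets $\bR_u\times\bZ_{\kappa'}\times\bA(\kappa,\kappa')$. These posets are $(\kappa')^{++}$-cc and have size $\lambda_{\kappa'}$.

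For $\eta\in I_\kappa$ list nice names for the values of all these functions at $\eta$. As $\bA$ is $\lambda_{\kappa'}$-closed, the list lies in $M^-$, and there are only $\lambda_{\kappa'}$ possible lists. Since $\kappa''$ remains regular, some set $B\subset I_\kappa$ of size $\lambda$ has a constant list, and $B\in M^-$. Let $q_{\xi+1}$ force this for a particular $B$, and change $g^*_{j(\xi)}(\kappa)$ to the index of $B$. Let $B^\xi_\gamma$ be the set with index $g_\xi(\gamma)$ if this is a subset of $I_\gamma$ of size $\lambda_\gamma$, and any such subset otherwise.

Take lower bounds at limits, and let $q^*$ be below all the $q_\xi$. The quotient of $j(\bM)$ by the final $g^*$ is $j(\kappa)$-directed closed. So Silver's argument completes the lifting to $V$.
\end{proof}

Fix this $j$. A function $f$ on the trivial points \emph{represents} $\hat f=j(f)(\kappa)$. Since $|H(\lambda_\beta)|=2^\beta$ for $\beta\in\cA$, every member of $H(\lambda)$ is represented. So are the members of $\bB(\gamma,\kappa)$, which are given by antichains of size $<\kappa$. For a function $b$ of two variables put $\hat b(v)=j(b)(v,\kappa)\in\bB(\kappa_v,\kappa)$.

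Let $u_0=\kappa$. Once a good point $u_\eta$ of $M$ is defined, choose a decreasing $\lambda$-sequence in $\bQ(\kappa,j(\kappa))^M$ below $q^*$, and let $H_\eta$ be the filter it generates in the completion. We require $H_\eta$ to meet $j(D)(u_\eta)$ for every function $D$ that assigns to each good $v\in V_\kappa$ a maximal antichain of $\bQ(\kappa_v,\kappa)$. This is possible because the poset is $\lambda$-closed and there are only $\lambda$ such functions. For $\zeta>0$ let $u_\zeta=(\kappa,\cF_\zeta,\cH_\zeta)$, where
\begin{align*}
\cF_\zeta&=\{A:u_\eta\in j(A)\text{ for all }\eta<\zeta\},\\
\cH_\zeta&=\{b:j(\hat b)(u_\eta)\in H_\eta\text{ for all }\eta<\zeta\}.
\end{align*}
We stop at the first $\zeta^*>0$ such that $u_{\zeta^*}\in j(A)$ for all $A\in\cF_{\zeta^*}$. Until then the filters strictly decrease, so $\zeta^*<\lambda^+$. The next theorem shows that the recursion does not break down earlier.

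\begin{theorem}\label{good}
Each $u_\zeta$ with $\zeta\le\zeta^*$ is good, both in $V$ and in $M$.
\end{theorem}

The two models have the same subsets of $\lambda$, so they agree about the goodness of $u_\zeta$. We argue by induction. Fix $\zeta>0$, and write $u,\cF,\cH,\bR$ for the objects associated with it. A \emph{stem} is a member $\pi$ of some $\bR_v$ with $v\in V_\kappa$ good, and then $\gamma_\pi=\kappa_v$. Three observations will be used freely.

\emph{Diagonalization.} Let $A_\iota\in\cF$ and $b_\iota\in\cH$ for $\iota\in V_\kappa$. Then $\{v:v\in A_\iota\text{ for all }\iota\in V_{\kappa_v}\}$ belongs to $\cF$. The function $b(v,\beta)=\bigwedge\{b_\iota(v,\beta):\iota\in V_{\kappa_v}\}$ belongs to $\cH$, because each $H_\eta$ is generated by a chain of cofinality $\lambda>\kappa$.

\emph{Making blocks.} Given $A\in\cF$, $b\in\cH$, $z$, and $a$ with $\hat a\ne0$, we can shrink $A$ to obtain a block. First remove a bounded part and the points $v$ with $\hat b(v)=0$. Next remove the trivial $\beta$ such that $a(\beta)=0$, or $b(v,\beta)=0$ for a remaining $v$. Finally remove, $\omega$ times over, the points that violate clause (4). Each $u_\eta$ with $\eta<\zeta$ stays in the $j$-image of the set throughout.

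\emph{Compatibility.} It follows that two blocks over $\gamma$ with top $u$ have a common direct extension if their pairs $(\hat z,\hat a)$ are compatible. Any common extension of these pairs can be realized.

There are only $\kappa$ stems, so the last observation and Lemma \ref{prep} give (G1).

For a statement $\varphi$ of the forcing language, a stem $\pi$ and $z^*\in\bZ_\kappa$, put
\[\|\varphi\|_{\pi,z^*}=\bigvee\{\hat a:\pi\cat(u,A,z,a,b)\Vdash\varphi\text{ for some block with }z^*\le\hat z\}.\]
This member of $\bB(\gamma_\pi,\kappa)$ increases when $\pi$ or $z^*$ is strengthened. Call $z^*$ \emph{stable} for $\varphi$ if no strengthening of $z^*$ changes any of the values $\|\varphi\|_{\pi,z^*}$ and $\|\neg\varphi\|_{\pi,z^*}$. For a single $\pi$ this holds on a dense open set, since $\bZ_\kappa$ is $\kappa$-closed and the algebra is $\gamma_\pi''$-cc. By Lemma \ref{prep}, densely many $z^*$ are stable for any $\kappa$ given statements. We omit a stable $z^*$ from the notation, and write $\beta\mapsto\|\varphi\|_\pi(\beta)$ for a representing function.

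\begin{lemma}\label{suff}
Let $\hat z$ be stable for the statements $\varphi_\iota$ $(\iota\in V_\kappa)$. There are $A\in\cF$ and $b\in\cH$ with the following property. Suppose that $G$ follows $(A,z,b)$ above a point $v$ with successor $\beta$, and that $\iota\in V_\beta$. If $\|\varphi_\iota\|_\pi(\beta)\in G(\kappa_v,\beta)$ for some $\pi\in G\res v$, then $\varphi_\iota$ holds in $V[G]$.
\end{lemma}

\begin{proof}
Fix $\pi$ and $\iota$. Fewer than $\kappa$ blocks $(u,A_k,z_k,a_k,b_k)$ suffice to give the supremum $\|\varphi_\iota\|_\pi$. Let $b_{\pi,\iota}=\bigwedge_kb_k$. Choose $A_{\pi,\iota}\subset\bigcap_kA_k$ in $\cF$ so that its trivial members $\beta$ satisfy $z(\beta)\le z_k(\beta)$ for all $k$ and $\|\varphi_\iota\|_\pi(\beta)=\bigvee_ka_k(\beta)$. Diagonalize over $(\pi,\iota)$. In the situation of the lemma some $a_k(\beta)$ lies in $G(\kappa_v,\beta)$. By (F), $G$ contains $\pi$ followed by the $k$-th block.
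\end{proof}

The next lemma is our form of the Prikry property.

\begin{lemma}\label{prikry}
Let $\hat z$ be stable for $\varphi$, let $\pi_0\in\bR_{v_0}$ be a stem, and let $0\neq a_0\in\bB(\kappa_{v_0},\kappa)$. Then $a_0$ meets $\|\varphi\|_\pi\vee\|\neg\varphi\|_\pi$ for some $\pi\le\pi_0$ in $\bR_{v_0}$.
\end{lemma}

\begin{proof}
Take $A$ and $b$ from Lemma \ref{suff} for $\varphi^0=\varphi$ and $\varphi^1=\neg\varphi$. Let $m_\pi(\beta)$ be the complement of $\|\varphi^0\|_\pi(\beta)\vee\|\varphi^1\|_\pi(\beta)$. For each stem with $\hat m_\pi\ne0$ choose a block $x_\pi=(u,A_\pi,z,m_\pi,b)$ over $\gamma_\pi$ with $A_\pi\subset A$. For $v\in A_\pi$ put
\[b_\pi(v,\beta)=\bigwedge\{m_{\pi\cat y}(\beta):y\le^*x_\pi\res v\},\]
and let $b_\pi$ be $1$ elsewhere.

\begin{claim}
$b_\pi\in\cH$.
\end{claim}

\begin{proof}
Suppose that $j(\hat b_\pi)(u_\eta)\notin H_\eta$ for some $\eta<\zeta$. For each $v\in A_\pi$ there is a maximal antichain each member of which lies below $\hat b_\pi(v)$ or below some $\|\varphi^d\|_{\pi\cat y}$ with $y\le^*x_\pi\res v$. By the choice of $H_\eta$ there are $d<2$ and $y\le^*j(x_\pi)\res u_\eta$ with
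\[j(\|\varphi^d\|)_{\pi\cat y}\in H_\eta.\]
We define sets $A^<,A^=$ and blocks $y_v$.

If $\eta=0$, let $z_y$ and $a_y$ represent the two components of $y$. For trivial $v$ put $y_v=(v,z_y(v),a_y(v))$. Let $A^<=\emptyset$, and let $A^=$ be the set of trivial $v\in A_\pi$ with $y_v\le^*x_\pi\res v$.

If $\eta>0$, write $y=(u_\eta,A^<,z_y,a_y,b_y)$. Since $\eta<\zeta^*$, we may shrink $A^<$ so that $u_\eta\notin j(A^<)$. For nontrivial $v$ let $y_v$ consist of the top $v$ and the restrictions of the components of $y$ to $V_{\kappa_v}$. Let $A^=$ be the set of nontrivial $v\in A_\pi\setminus A^<$ for which $y_v$ is a block.

In both cases $u_\eta\in j(A^=)$, and $j(v\mapsto y_v)$ takes the value $y$ at $u_\eta$. Let $A^>$ be the set of nontrivial $v\in A_\pi$ for which $A^=\cap V_{\kappa_v}$ is $\cF_v$-positive. The three sets are disjoint, since $A^<\cap V_{\kappa_v}\in\cF_v$ for nontrivial $v\in A^<\cup A^=$. Their $j$-images contain the points $u_{\eta'}$ with $\eta'<\eta$, with $\eta'=\eta$, and with $\eta<\eta'<\zeta$, respectively. Put
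\[b'(v,\beta)=\begin{cases}b_y(v,\beta)&\text{if }v\in A^<,\\ b(v,\beta)\wedge\|\varphi^d\|_{\pi\cat y_v}(\beta)&\text{if }v\in A^=,\\ b(v,\beta)&\text{otherwise.}\end{cases}\]
Then $b'\in\cH$. So there is a block $x'=(u,A',z_y,a_y,b')\le^*x_\pi$ with $A'\subset A^<\cup A^=\cup A^>$.

Let $G$ contain $\pi\cat x'$. By density some point of $G$ after $\pi$ lies in $A^=$. Let $v$ be the first point after $\pi$ that is not in $A^<$. Again by density, any point of $G$ in $A^>$ is a limit of points in $A^=$, so $v\in A^=$. Now $\pi\cat y_v\in G\res v$. This is immediate if $\eta=0$, and it follows from (F) for $\bR_v$ if $\eta>0$. By the definition of $b'$ and Lemma \ref{suff}, $\varphi^d$ holds in $V[G]$.

Thus $\pi\cat x'$ forces $\varphi^d$, and stability gives $\hat a_y\le\|\varphi^d\|_\pi$. This contradicts $0\ne\hat a_y\le\hat m_\pi$.
\end{proof}

Suppose now that $a_0\le\hat m_\pi$ for all $\pi\le\pi_0$ in $\bR_{v_0}$. By diagonalization there is a block $x=(u,A^*,z,a,b^*)$ over $\kappa_{v_0}$, with $b^*\le b$, that satisfies two requirements. First, $x\le^*x_\pi$ for all these $\pi$. Second, if $v\in A^*$ and $\pi\in V_{\kappa_v}$ is a stem with $\hat m_\pi\neq0$, then $v\in A_\pi$ and $b^*(v,\cdot)\le b_\pi(v,\cdot)$.

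Induction on the number of points added to $x$ shows that every extension $\pi\cat y$ of $\pi_0\cat x$ has $\hat m_\pi\ne0$ and $y\le^*x_\pi$. The definition of $b_\pi$ is exactly the induction step. By stability no such extension decides $\varphi$, which is absurd.
\end{proof}

\begin{corollary}\label{local}
Let $\pi_0\cat x$ be a condition whose $\hat z$ is stable for $\varphi_\iota$ $(\iota\in V_\kappa)$. A direct extension of $x$ makes the condition force the following. If $v$ is the last top of $\pi_0$ or a later point, $\beta$ is its successor and $\iota\in V_\beta$, then
\[\varphi_\iota\iff\|\varphi_\iota\|_\pi(\beta)\in G(\kappa_v,\beta)\text{ for some }\pi\in G\res v.\]
\end{corollary}

\begin{proof}
By Lemma \ref{prikry} the nonzero pairs $(\pi,\|\varphi_\iota\|_\pi)$ and $(\pi,\|\neg\varphi_\iota\|_\pi)$ are predense in $\bR_v\times\bB(\kappa_v,\kappa)$. By diagonalization we may assume the same for the values of the representing functions at each trivial $\beta$ of our set with $v,\iota\in V_\beta$. Now apply Lemma \ref{suff} to the statements and their negations.
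\end{proof}

Clause (G2) follows. Given a name for a bounded subset $X$ of $\lambda_{\kappa_v}$ and a condition in which $v$ is a top, apply the corollary to the statements $\iota\in X$. It puts $X$ into $V[G\res\beta]$ for a trivial point $\beta$, and $\beta$ satisfies (G2). In particular, $\kappa$ remains a strong limit cardinal. Clause (G3) is proved in the next section.

\begin{proposition}\label{reg}
If $\zeta=\zeta^*$, then $\bR$ forces that $\kappa$ is inaccessible.
\end{proposition}

\begin{proof}
Suppose that $p$ forces $\dot f:\delta\to\kappa$ to be cofinal, where $\delta<\kappa$. Extend $p$ as in Corollary \ref{local} for the statements $\dot f(\iota)=\eta$. By the choice of $\zeta^*$ the point $u$ can be added to $j(p)$, and the part of the resulting condition up to $u$ is $p$. Let $G^*$ be $M$-generic below it. Then $G=G^*\res u$ is $V$-generic for $\bR$.

If $\dot f^G(\iota)=\eta$, then the right side of the equivalence in the corollary holds at a sufficiently large point of $G$. All the objects mentioned there lie in $V_\kappa$. By elementarity $j(\dot f)^{G^*}(\iota)=\eta$. So the range of $j(\dot f)^{G^*}$ is contained in $\kappa$, although it should be cofinal in $j(\kappa)$.
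\end{proof}

\section{on the tree principle above a singular cardinal}

We continue with $\bR=\bR_{u_\zeta}$. First we turn Lemma \ref{lift} into a statement about $\bR$-names.

\begin{lemma}\label{code}
Each $\bR$-name $\dot\eps$ for a member of $3$ can be given a \emph{code} $r(\dot\eps)\subset U$ of size $<\sigma$ so that the following holds. Suppose that $\langle r_f:f\in2^{<\kappa}\rangle\in U^\xi$, that $F\in2^\kappa$, and that $r(\dot\eps_\eta)=r_{F\res(\eta+1)}$ for all $\eta<\kappa$. Then $\bR$ forces that, for all large $\gamma\in C$, the map $\eta\mapsto\dot\eps_\eta$ is constant on
\[S_\gamma=\{\eta\in B^\xi_\gamma:F\text{ vanishes on }[\gamma,\eta]\}.\]
\end{lemma}

\begin{proof}
Choose a maximal antichain of conditions $z^*\in\bZ_\kappa$ that are stable for the three statements $\dot\eps=d$. For each such $z^*$, each stem $\pi$ and each $d$, choose an antichain of $\bQ(\gamma_\pi,\kappa)$ with supremum $\|\dot\eps=d\|_{\pi,z^*}$. The code consists of the tuples $(z^*,\pi,d,q)$ with $q$ in that antichain.

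Take a condition with a nonempty stem. By Lemma \ref{prep} we may extend it so that its $\hat z$ lies below a member of the antichain chosen for $\dot\eps_\eta$, for every $\eta<\kappa$.

Let $v$ be good, $\gamma=\kappa_v$ and $f\in2^\gamma$. We define an $\bR_v\times\bQ(\gamma,\kappa)$-name $\dot n_{v,f}$ for a function on $I_\gamma$. Given $\eta\in I_\gamma$, extend $f$ by zeros to a sequence $f'$ of length $\eta+1$. Let $(\pi,q)$ force $\dot n_{v,f}(\eta)=d$ whenever $\pi\in\bR_v$ and $(z^*,\pi,d,q)\in r_{f'}$ for some $z^*\ge\hat z$. If this does not define a name for a member of $3$, use the value $0$. By Lemma \ref{prikry} and the observation on compatibility, this exception does not occur when $f=F\res\gamma$ and $\eta\in S_\gamma$.

The function $n(v)=\{\dot n_{v,f}:f\in2^\gamma\}$ is a local family. It lies in $U^\xi$, because its definition does not mention $F$. Let $b(v,\cdot)$ represent the value in $\bB(\gamma,\kappa)$ of the statement that $\bR_v$ forces all members of $n(v)$ to be constant on $B^\xi_\gamma$. Each $H_\eta$ contains $q^*$, so $b\in\cH$ by Lemma \ref{lift}. For $\eta,\eta'\in S_\gamma$, $\pi\in\bR_v$ and $d\ne d'$ we have
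\[\hat b(v)\wedge\|\dot\eps_\eta=d\|_\pi\wedge\|\dot\eps_{\eta'}=d'\|_\pi=0.\]
Extend the last block directly so that it lies below $b$, so that these equations hold for the representing functions at each of its trivial points above $v$, and so that Corollary \ref{local} applies to the statements $\dot\eps_\eta=d$. The resulting condition forces the conclusion at all points after its stem.
\end{proof}

\begin{proof}[Proof of \textup{(G3)}, completing Theorem \ref{good}]
We use the setting described before Proposition \ref{succ}, with $\alpha=\kappa$ and $\bP=\bR$. Assume that $C\in W$ and that $\kappa$ is singular in $W$. We shall find a frame for $c$.

In $W$ choose a cofinal $C_0\subset C$ of order type $<\kappa$, and put $E=\bigcup_{\gamma\in C_0}I_\gamma$. We make a special choice of $e$. Fix in $U$ an injection $(\ell,X)\mapsto\ell^X$ into $\lambda$, defined for $\ell<\lambda$ and nonempty bounded $X\subset\kappa$, such that $\ell^X>\ell$ and the range omits $\lambda$ ordinals. Put $\ell^\emptyset=\ell$. Choose the surjection $e\in W$ so that
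\begin{equation}\label{guard}
e(\ell^X)=\begin{cases}e(\ell)&\text{if }X\cap E=\emptyset,\\ \emptyset&\text{otherwise.}\end{cases}
\end{equation}
For $q\in\bT$ let $q^X$ be obtained by applying $\ell\mapsto\ell^X$ to each entry. For $t,s\in T$ let $h(t,s)$ be the least value that $t$ allows at $s$, or $2$ if there is none.

Fix names for all these objects, and work below a condition of $G$ that forces their stated properties. For $p,p'\in(\lambda^{<\lambda})^V$ let $R(p,p')$ be the code of the name for $h(\bar e(p),\bar e(p'))$. In the next two claims we force over $V^1$ with $(\bT\times\bC')*i(\bR)$.

\begin{claim}\label{c1}
For $p,p'\in\bT$ there are $q,q'\in\bT$ such that $p\cat q$ alone forces $i(h)(t^*,\bar e(p'\cat q'))\ne2$.
\end{claim}

\begin{proof}
Work in $V^1[\bx]$, where $\bx\supset p$. By Lemma \ref{emb}, $K=\bC'*i(\bR)$ is $\sigma$-cc there. Build an antichain of conditions $k_\eta\in K$ and an increasing sequence $q_\eta\in\bT$ such that $k_\eta$ forces $i(h)(t^*,\bar e(p'\cat q_\eta))\ne2$. While the antichain is not maximal, (A) lets us continue by adding one entry to the union of the earlier sequences. The process stops before $\sigma$. The union $q'\in\bT$ works for all of $K$, and an initial segment of $\bx$ forces this.
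\end{proof}

\begin{claim}\label{c2}
For $p,p'\in\bT$ there are $q\in\bT$ and a $\bC'$-name $\dot r\in V^1$ such that $p\cat q$ alone forces $i(R)(\bx,p')=\dot r$.
\end{claim}

\begin{proof}
The code is a subset of $U'$ of size $<\sigma$. So in $V^1[\bx]$ it has a $\bC'$-name of size $<\sigma$. By Lemma \ref{emb} this name lies in $V^1$.
\end{proof}

We now construct in $V^1$ sequences $p_f\in\bT$, for $f\in2^{<\kappa}$, that increase along branches. Each level will be \emph{coherent}, which means that $\bar e(p_f)=\bar e(p_{f'})$ is forced to hold whenever $f$ and $f'$ agree on $E$.

To \emph{extend $f$ by $q$} means to append $q^X$ to $p_{f'}$ for every $f'$ on the level of $f$, where $X$ is the set of places at which $f$ and $f'$ differ. By \eqref{guard} this preserves coherence. It appends $q$ itself to $p_f$, and it leaves $\bar e(p_{f'})$ unchanged if $f'$ differs from $f$ somewhere on $E$.

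Start with $p_\emptyset=\emptyset$ and take unions at limit levels. At level $\eta+1$ begin with $p_f=p_{f\res\eta}$. Then treat the sequences $f\in2^{\eta+1}$ one at a time, writing $f^\dagger$ for $f$ with its last value flipped.
\begin{enumerate}
\item Apply Claim \ref{c1} to $p_f$ and $p_{f^\dagger}$, and put $p_f'=p_{f^\dagger}\cat q'$. Extend $f$ by $q$ and $f^\dagger$ by $q'$.
\item Apply Claim \ref{c2} to the new $p_f$ and to $p_f'$. Extend $f$ accordingly, and call the name $\dot r_f$.
\end{enumerate}
If the length of $f$ is not a successor, let $\dot r_f$ name the empty set.

The system of all $p_f$ and $p'_f$ has size $\kappa$, so it belongs to $H(\lambda)^V$. Put $s_f=\bar e(p'_f)$. The construction gives
\begin{equation}\label{side}
s_f\subset\bar e(p_{f^\dagger})\qquad\text{if }f\in2^{\eta+1}\text{ and }\eta\in E.
\end{equation}
The sequence $\langle r_f:f\in2^{<\kappa}\rangle$ of the values of the names $\dot r_f$ is coded by fewer than $\sigma$ members of $U'$. So it lies in $U'[g\times g']$, and it depends on fewer than $\sigma$ coordinates there. Since $\bC'$ is $\sigma$-cc, there is a single $\xi<\sigma$ such that $\bC'$ forces it into
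\[U'[(g\times g')\res(i(\lambda)\setminus[\xi,\sigma))]=i(U^\xi).\]

Only now do we choose the branches. In $V$ we have $|B^\xi_\gamma|=2^\gamma$. Given a subset $y$ of $\kappa$ in $V$, let $F$ take the value $1$ exactly once in each $I_\gamma$, at a member of $B^\xi_\gamma$ that codes $y\cap\gamma$, and the value $0$ elsewhere. This gives a family $\Phi\in V\cap W$ of $\lambda$ functions, any two of which differ on all large $I_\gamma$, and hence on $E$. For $F\in\Phi$ put
\[p_F=\bigcup_{\eta<\kappa}p_{F\res\eta}\in\bT,\qquad D_F=\bigcup_{\gamma\in C_0}\{\eta\in B^\xi_\gamma:F\text{ vanishes on }[\gamma,\eta)\}.\]
Call a function $D_F\to2$ \emph{simple} if, for all large $\gamma\in C_0$, it is constant on $D_F\cap I_\gamma$ with the last point removed. As $\kappa$ is a strong limit and $|C_0|<\kappa$, there are at most $\kappa$ simple functions.

\begin{claim}
The nodes $t$ for which $\eta\mapsto h(t,s_{F\res(\eta+1)})$ is a simple function on $D_F$ are dense above $\bar e(p_F)$.
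\end{claim}

\begin{proof}
Given $s\supset\bar e(p_F)$, use (B) to get $\bx\supset p_F$ with $t^*\supset s$. By step (1) the values $i(h)(t^*,s_{F\res(\eta+1)})$ are all $0$ or $1$. By step (2) their names have the codes $r_{F\res(\eta+1)}$ in $N$. Lemma \ref{code} holds in $N$ with the same sets $B^\xi_\gamma$, so $t^*$ gives a simple function. The parameters $s$, $D_F$, $C_0$ and $\langle s_f\rangle$ are fixed by $i$. Hence some $t\supset s$ in $T$ gives a simple function too.
\end{proof}

In $W$ the tree $T$ is $\lambda$-closed and $\kappa<\lambda$. So there are $s_F\supset\bar e(p_F)$ and a single simple function $\psi_F$ that is given by densely many nodes above $s_F$.

Let $F'\ne F$ be in $\Phi$, and let $\eta$ be the first member of $E$ at which they differ. Then $\eta\in D_F$. Also $F'\res(\eta+1)$ agrees on $E$ with $(F\res(\eta+1))^\dagger$. By coherence and \eqref{side}, $s_{F'}\supset s_{F\res(\eta+1)}$. Therefore the nodes $s_F$ and the values $\eps_{F'F}=\psi_F(\eta)$ form a frame in $W$. Lemma \ref{frame} finishes the proof.
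\end{proof}

\section{on the consistency of $|X|\le 2^{s(X)}$}

Let $G$ be generic for $\bR_{u_{\zeta^*}}$, and put $C^*=C\cup\{\gamma':\gamma\in C\cup\{0\}\}$. For consecutive $\delta<\beta$ in $C^*\cup\{0\}$, the filter $G$ provides a generic $Z_\beta\times K_\delta\times a^\delta$ for
\[\bZ_\beta\times\Col(\lambda_\delta,\theta_\delta)\times\Add(\lambda_\delta,\lambda_\beta).\]
Let $G_0$ be trivial, let $G_\delta=G\res v$ if $\delta=\kappa_v$ is a limit point of $C$, and let $G_\beta=G_\delta\times Z_\beta\times K_\delta\times a^\delta$. For $\delta\in C^*$ the filter $G_\delta$ is generic for a $\delta^{++}$-cc poset of size $\lambda_\delta$. By (G2) and (E), all bounded subsets of $\lambda_\delta$ in $V[G]$ lie in $V[G_\delta]$.

The interleaved posets are closed only in the sense of $V$. To obtain $\LL$ we pass to an inner model in which they are replaced by posets that are closed over the preceding part.

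Let $Y_0\in V$ be a set of ordinals that codes $H(\lambda_\kappa^+)^V$. By recursion on $\delta\in C^*\cup\{0\}$ we define objects $k^\delta$ and $c^\delta$. Put
\[W_\delta=L[Y_0,\ C^*\cap\delta,\ \langle k^\eta,c^\eta:\eta<\delta\rangle]\subset V[G_\delta].\]
Write $\tau=\lambda_\delta$ and $\theta=\theta_\delta$, and let $\beta$ be the successor of $\delta$. In $W_\delta$ we have $\tau^{<\tau}=\tau$. Also $\theta$ is measurable there, since $W_\delta$ lies between $L[Y_0]$ and a small generic extension of it. The choices below are the least ones in the canonical well-ordering of $W_\delta$.

Enumerate $\Col(\tau,{<}\theta)^{W_\delta}$ in type $\theta$. Then $K_\delta:\tau\to\theta$ lists conditions. Go through the list, and add each condition to the union formed so far if it is compatible with that union. The partial unions belong to $W_\delta$. By density the result $k^\delta$ is $W_\delta$-generic for this L\'evy collapse.

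Next choose $e:\tau\to\tau^{<\tau}$ in $W_\delta$ such that every sequence in $W_\delta$ of fewer than $\tau$ members of $\tau^{<\tau}$ occurs as a run of consecutive values of $e$. With $\bar e$ denoting concatenation as before, put
\[a^*_\xi=\bar e(a^\delta_\xi),\qquad c^\delta_\xi=\bar e(Z_\beta(\xi))\cat a^*_\xi\qquad(\xi<\lambda_\beta).\]
The sequence $a^*$ is generic for $\Add(\tau,\lambda_\beta)^{W_\delta}$ over $W_\delta[k^\delta]$. To see this, let $p\in\Add(\tau,\lambda_\beta)^V$ and let $q\in W_\delta$ extend its image under $\bar e$. Cover $\dom q$ by a set $\{\xi_\iota:\iota<\mu\}$ enumerated in $V$, with $\mu<\tau$. Choose $\ell$ such that $e(\ell+\iota)$ is the missing piece of $q(\xi_\iota)$ for each $\iota$. Appending $\ell+\iota$ to $p(\xi_\iota)$ gives a condition in $V$ whose image extends $q$.

Finally let $W=L[Y_0,C^*,\langle k^\delta,c^\delta:\delta\in C^*\cup\{0\}\rangle]\subset V[G]$.

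\begin{lemma}\label{inner}
Every subset $A$ of $\theta$ in $W$ belongs to a model $N\subset W$ which is a generic extension of $W_\delta$ by $\Col(\tau,{<}\theta)\times\Add(\tau,\theta)$.
\end{lemma}

\begin{proof}
We know that $A\in V[G_\beta]$. The poset that adds $G_\delta\times K_\delta\times a^\delta$ is $\theta^+$-cc, and $\bZ_\beta$ is $\theta^+$-closed. By (E) there is $J\in V$ of size $\theta$ such that
\[A\in N_1=V[G_\delta][K_\delta][a^\delta\res J].\]
Put $N=W_\delta[k^\delta][a^*\res J]\subset N_1$. Since $Z_\beta\res J\in V$, we have $N\subset W$.

Let $H$ be the rest of $G$, consisting of $Z_\beta$, the part of $a^\delta$ off $J$, and everything after $G_\beta$. It is generic over $N_1$ for a poset in $L[Y_0]$. In $N[H]$ we can compute $c^\delta$ and continue the recursion, so $W\subset N[H]$. By (M), $A\in N$.
\end{proof}

It follows that $W$ and $W_\delta$ have the same bounded subsets of $\tau$, and that in $W$ the cardinal $\tau$ is regular and $\theta=\tau^+$.

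\begin{lemma}\label{bound}
Let $\delta\in C^*$. If $\delta$ is a limit point of $C^*$, assume that it is singular in $W$. Then in $W$ every Hausdorff space $X$ with $s(X)<\tau=\lambda_\delta$ satisfies $|X|\le\tau$ and $\rho(X)\le\tau$.
\end{lemma}

\begin{proof}
First, $W_\delta$ satisfies $\TT(\tau)$. Given a coloring in $W_\delta$, code it by a set $Y\subset\tau$ in $W_\delta$, together with $H(\tau)^{W_\delta}$, $H(\tau)^V$ and $C\cap\delta$. It suffices that $\TT(\tau)$ holds in $L[Y]$. If $\delta$ is a limit point, this is (G3). If $\delta$ has predecessor $\gamma$, then $c^\gamma$ is computed in $W_\gamma$ from the functions $Z_\delta(\xi)\cat a^\gamma_\xi$. So $W_\delta$ lies in an extension of $V[G_\gamma][K_\gamma]$ by $\bC(\lambda_\gamma,\delta,\tau)^{U_\delta}$, and Proposition \ref{succ} applies.

By Lemma \ref{frame}, every model $N$ as in Lemma \ref{inner} satisfies $\TT(\tau)$. It also satisfies $\LL(\tau)$. Indeed, let $j_\theta$ be the ultrapower of $W_\delta$ by a normal measure on $\theta$. The image of $\Col(\tau,{<}\theta)\times\Add(\tau,\theta)$ is the product of this poset with a poset $Q$ that is $\tau$-closed in $N$. Forcing with $Q$ lifts $j_\theta$ to $N$, and $\{A:\theta\in j_\theta(A)\}$ is the required ultrafilter. So Theorem \ref{top} applies in every such $N$.

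Suppose that $|X|>\tau$ in $W$. Take a subspace with underlying set $\theta$, and choose disjoint neighborhoods for each pair of its points. This family is coded by a subset of $\theta$, so it lies in some $N$. There it generates a Hausdorff topology on $\tau^+$ with no discrete subspace of size $s(X)^+$. This contradicts Theorem \ref{top}.

So we may assume that $X\subset\tau$. Suppose that $X$ has $\theta$ regular open sets. Take these sets, their exteriors, and disjoint neighborhoods for all pairs of points. In some $N$ they generate a Hausdorff topology of spread $<\tau$ in which the given sets are still regular open. This again contradicts Theorem \ref{top}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{reg}, $\kappa$ is inaccessible in $W$. Let $\kappa^*$ be the least inaccessible of $W$. Our model is $(V_{\kappa^*})^W$.

Let $X$ be a Hausdorff space in it, let $\nu=s(X)$, and let $\delta\in C^*$ be least with $\nu<\lambda_\delta$. If $\delta$ has a predecessor $\gamma$ in $C^*\cup\{0\}$, then $\lambda_\gamma\le\nu$. The functions $c^\gamma_\xi$ are distinct by genericity, so $2^\nu\ge\lambda_\delta$. If $\delta$ is a limit point, then $\delta\le\nu$, and the subsets of $\delta$ in $V$ show that $2^\nu\ge\lambda_\delta$. In this case $\delta$ is a strong limit cardinal below $\kappa^*$, so it is singular in $W$. In both cases Lemma \ref{bound} gives
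\[|X|\le\lambda_\delta\le2^\nu\qquad\text{and}\qquad\rho(X)\le\lambda_\delta\le2^\nu.\qedhere\]
\end{proof}

\section{what if $X$ is not regular?}

Theorem \ref{main} needs only the Hausdorff property, but Corollary \ref{cor} fails for Hausdorff spaces in every model. The case $\nu=\omega$ of the following example also gives a negative answer to Problem 2.9 of \cite{DJ}.

\begin{proposition}
For every infinite $\nu$ there is a Hausdorff space $X$ with $hL(X)\le\nu$ and $o(X)\ge w(X)>2^\nu$.
\end{proposition}

\begin{proof}
Let $\mu$ be least with $2^\mu>2^\nu$, and let $X$ be the tree $2^{<\mu}$. Then $|X|\le2^\nu$, so $X$ carries a Hausdorff topology with a base $\mathcal B$ of size $\le\nu$. Refine this topology by declaring every branch of length $\mu$ closed. Then $o(X)\ge2^\mu$.

Suppose that $\langle x_\alpha:\alpha<\nu^+\rangle$ is right separated by neighborhoods $B_\alpha\setminus F_\alpha$, where $B_\alpha\in\mathcal B$ and $F_\alpha$ is a finite union of branches. We may assume that the $B_\alpha$ are all equal. Then $x_\beta\in F_\alpha$ whenever $\alpha<\beta$. Infinitely many of the points lie on one branch of $F_0$, so there are $\alpha<\beta$ with $x_\alpha\subset x_\beta$. Since $F_\alpha$ is closed downwards, $x_\alpha\in F_\alpha$, a contradiction.

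Hence $hL(X)\le\nu$. Now $w(X)^\nu\ge o(X)>2^\nu$ gives $w(X)>2^\nu$.
\end{proof}

\end{document}
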